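\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\leq}{\leqslant}
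\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Roots of Polynomial Congruences to Semiprime Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[X]$ be irreducible of any degree $d\geq 2$. It is shown that the points
\[
\Big(\frac{\nu}{n},\frac{\nu^2}{n},\dots,\frac{\nu^{d-1}}{n}\Big),\qquad f(\nu)\equiv 0 \pmod n,
\]
are equidistributed modulo $1$ when $n$ runs over the products of two primes. We also obtain a power saving for bilinear Weyl sums over the roots to moduli $nq$, where $n\leq N$ and $q$ is a prime of size between $(\log N)^{1+\eps}$ and $N^{1/d-\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

We prove two theorems on the roots of polynomial congruences of arbitrary degree. Throughout, $f\in\Z[X]$ is a fixed polynomial of degree $d\geq2$ which is irreducible over $\Q$. We write $e(t)=e^{2\pi i t}$, and $\log_2$, $\log_3$ are iterated logarithms. A \emph{root} is a pair of integers $(n,\nu)$ with $0\leq\nu<n$ and $f(\nu)\equiv0\pmod n$. To it we attach the point
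\[
\Theta(n,\nu):=\Big(\frac{\nu}{n},\frac{\nu^2}{n},\dots,\frac{\nu^{d-1}}{n}\Big)\in(\R/\Z)^{d-1}.
\]
The discrepancy of a finite non-empty set $\cS$ of roots is
\[
\disc(\cS):=\sup_{\Omega}\Big|\frac{|\{(n,\nu)\in\cS:\ \Theta(n,\nu)\in\Omega\}|}{|\cS|}-\operatorname{vol}(\Omega)\Big|,
\]
where $\Omega$ runs over the boxes in $(\R/\Z)^{d-1}$.

\begin{theorem}\label{thm:semiprime}
Let $\cS(x)$ be the set of roots $(n,\nu)$ such that $n\leq x$ and $n$ is a product of two distinct primes. For large $x$, we have
\[
\disc(\cS(x))\ll_f\frac{\log_3x}{\log_2x}.
\]
In particular, the fractions $\nu/n$ to these moduli are equidistributed modulo $1$.
\end{theorem}

\begin{remark}\label{rem:subset}
The roots modulo the two primes may be restricted at will. Let $\cP$ be any set of roots to prime moduli which has $\gg y/\log y$ members of modulus at most $y$, for all large $y$. Then Theorem \ref{thm:semiprime} holds, with a constant depending on $\cP$, for the roots $(pq,\nu)$ whose reductions modulo $p$ and modulo $q$ both lie in $\cP$. For example, one may keep only the completely split primes, or only the least root modulo each prime. The proof will be given in this generality.
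\end{remark}

For the second theorem, let $\Delta$ be the absolute value of the product of the leading coefficient and the discriminant of $f$. Let $\cR(N)$ be the set of roots $\br=(n,r)$ with $n\leq N$ and $\gcd(n,\Delta)=1$. Let $\cQ$ be the set of roots $\bq=(q,\rho)$ with $q$ prime and $Q<q\leq2Q$. If $q\nmid n$, we denote by $\br*\bq$ the root $(nq,\nu)$ with $\nu\equiv r\pmod n$ and $\nu\equiv\rho\pmod q$. For $\bh\in\Z^{d-1}$, we write $|\bh|$ for the maximum norm.

\begin{theorem}\label{thm:bilinear}
Let $\eps>0$ be fixed. There is $\eta_0=\eta_0(d,\eps)>0$ such that the following statements hold if $N$ is large and
\begin{equation}\label{eq:range}
(\log N)^{1+\eps}\leq Q\leq N^{1/d-\eps}.
\end{equation}

\emph{(A)}\quad For all but at most $N^{1-\eta_0}$ roots $\br=(n,r)\in\cR(N)$, we have
\[
\disc\big(\{\br*\bq:\ \bq\in\cQ,\ q\nmid n\}\big)\leq Q^{-\eta_0}.
\]

\emph{(B)}\quad If $0<|\bh|\leq N$, and if $w(\br)$ and $b(\bq)$ are complex numbers of modulus at most $1$, then
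\[
\sum_{\br\in\cR(N)}\ \sum_{\substack{\bq\in\cQ\\ q\nmid n}}w(\br)\,b(\bq)\,e\big(\bh\cdot\Theta(\br*\bq)\big)\ll Q^{1-\eta_0}\sum_{\br\in\cR(N)}|w(\br)|+QN^{1-\eta_0}.
\]
\end{theorem}

In 1964, Hooley \cite{H64} proved that the fractions $\nu/n$ are equidistributed when $n$ runs over all positive integers. It is conjectured that the same holds for prime moduli. For quadratic $f$ this was proved by Duke, Friedlander and Iwaniec \cite{DFI} in 1995 for negative discriminants, and by T\'oth \cite{To} in 2000 for positive ones. Both proofs rest on estimates for sums of Kloosterman sums. For general $f$ the conjecture is open. The question of the joint distribution of $\nu/p,\dots,\nu^{d-1}/p$ was raised by Hrushovski \cite{Hr}.

The closest earlier work is that of Kowalski and Soundararajan \cite{KS}. They showed that Hooley's theorem reflects a mixing property of the Chinese remainder theorem, and they proved its analogue for the points $\Theta(n,\nu)$. They also treated moduli with exactly $k$ prime factors, provided that $k$ tends to infinity and does not grow too fast. Their result for fixed $k$ requires many residue classes modulo each prime, so it does not give equidistribution for the roots of a fixed polynomial.

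The arguments of \cite{H64} and \cite{KS} find cancellation among the roots to a single modulus. A product of two large primes has at most $d^2$ roots, so in Theorem \ref{thm:semiprime} the cancellation must come from different moduli. We are not aware of a published equidistribution theorem, valid in every degree, for moduli with a bounded number of prime factors.

Our starting point is the parametrization of roots by generators of ideals. It was used by Hooley \cite{H78} and Heath-Brown \cite{HB} for $X^3+2$, and by Dartyge \cite{Da} and Dartyge--Maynard \cite{DM} for certain quartics. See Welsh \cite{We} for general degree. As in \cite{HB}, we let only the rational coordinate $a$ of the generator vary. This gives a very short exponential sum in $a$ to a large modulus $D$ which does not depend on $a$. Heath-Brown estimates such sums by the $q$-analogue of van der Corput's method (see also Graham--Ringrose \cite{GR}), and for this he has to select values of $D$ which factor well.

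We make no assumption on the factorization of $D$. For the moduli $nq$, the part of the phase which is hard to control has the form $j_a\lambda_q$, where $j_a$ is an integer of size $N^{O(1)}$. The following proposition removes any phase of this form. The symbol $\E$ denotes the average over a finite set.

\begin{proposition}\label{prop:remove}
Let $\cA$ and $\cY$ be finite sets. For $a\in\cA$ and $y\in\cY$, let $u(a,y)$ and $b(y)$ be complex numbers of modulus at most $1$, and let $\lambda_y\in\R$. Let $\delta>0$ and $J\geq1$. Let $\cB$ be the set of $a\in\cA$ for which there is an integer $j_a$ with $|j_a|\leq J$ and
\[
\Big|\E_{y\in\cY}b(y)\,u(a,y)\,e(j_a\lambda_y)\Big|\geq\delta .
\]
Then for all positive integers $s$ and $k$, we have
\begin{equation}\label{eq:remove}
\Big(\frac{|\cB|}{|\cA|}\,\delta^{2k}\Big)^{s}\leq(2sJ+1)\E_{y_1,\dots,y_{2k}\in\cY}\Big|\E_{a\in\cA}\prod_{i=1}^{k}u(a,y_i)\,\overline{u(a,y_{k+i})}\Big|^{s}.
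\end{equation}
\end{proposition}

The proof applies H\"older's inequality in both variables, as in Vinogradov's method and in Karatsuba's work \cite{Ka} on short Kloosterman sums. What matters here is that the loss $2sJ+1$ grows only linearly with $s$. Hence any power saving in the inner average, however small, outweighs it when $s$ is large. In our application the inner average is an exponential sum whose modulus is composed of the small primes $q$, and the $q$-analogue of van der Corput's method applies to it. This leads to the next estimate, from which both theorems follow.

\begin{proposition}\label{prop:weyl}
Let $\eps>0$ be fixed. There is $\eta=\eta(d,\eps)\in(0,1/4]$ with the following property. Suppose that $N$ is large in terms of $f$ and $\eps$, that $Q$ satisfies \eqref{eq:range}, that $0<|\bh|\leq N$, and that $|b(\bq)|\leq1$ for $\bq\in\cQ$. Then the sum
\[
W(\br):=\sum_{\substack{\bq\in\cQ\\ q\nmid n}}b(\bq)\,e\big(\bh\cdot\Theta(\br*\bq)\big)
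\]
satisfies $|W(\br)|\leq Q^{1-\eta}$ for all but at most $N^{1-\eta}$ roots $\br=(n,r)\in\cR(N)$.
\end{proposition}

Unless stated otherwise, implied constants may depend on $f$ and $\eps$. All the results are unconditional.

\section{Lemmas for roots and exponential sums}

Let $\alpha$ be a complex zero of $f$, let $K=\Q(\alpha)$, and let $\cO$ be the ring of integers of $K$. If $p\nmid\Delta$, there are at most $d$ roots modulo $p$, and they correspond to the prime ideals of $\cO$ of norm $p$. So the prime ideal theorem gives
\begin{equation}\label{eq:PIT}
|\{\text{roots }(p,r):\ p\leq y,\ p\text{ prime}\}|\sim\frac{y}{\log y}\qquad(y\to\infty).
\end{equation}
In particular, $|\cQ|\sim Q/\log Q$.

The first lemma arranges the roots in one-parameter families.

\begin{lemma}\label{lem:lines}
There is a constant $C_0=C_0(f)\geq1$ such that the following holds with $A=\lceil C_0N^{1/d}\rceil$. Let $g(X)=h_1X+\dots+h_{d-1}X^{d-1}$, where $0<|\bh|\leq N$. After removing $O(N^{1-1/d})$ roots, one can partition $\cR(N)$ into $O(A^{d-1})$ sets $\cL$. For each $\cL$ there are non-zero integers $m$ and $D$, a monic $F\in\Z[X]$ of degree $d$, a polynomial $G\in\Z[X]$ with $1\leq\deg G\leq d-1$, and an injection $(n,r)\mapsto a$ from $\cL$ to $\Z\cap[-A,A]$, such that
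\begin{equation}\label{eq:line}
F(a)=mn\qquad\text{and}\qquad G(a)\equiv D\,g(r)\pmod n .
\end{equation}
The integers $m$, $D$ and the coefficients of $G$ are $O(N^d)$.
\end{lemma}

\begin{proof}
Let $c$ be the leading coefficient of $f$, so that $c\alpha\in\cO$, and put $\Lambda=\Z[1/\Delta]$. The polynomial $f/c$ is monic over $\Lambda$, and its discriminant is a unit of $\Lambda$. Hence $\Lambda[\alpha]\cong\Lambda[X]/(f)$ is the integral closure of $\Lambda$ in $K$, and it contains $\cO$.

A root $(n,r)\in\cR(N)$ defines a ring homomorphism $\varphi:\Lambda[\alpha]\to\Z/n\Z$ with $\varphi(\alpha)=r$. Its restriction to $\cO$ is surjective, so the kernel $\mathfrak n$ of this restriction has norm $n$. The ideal $\mathfrak n$ determines $n$ and $\varphi(c\alpha)=cr$, and therefore it determines the root.

Fix an integral ideal in each ideal class. For one of these, say $\mathfrak c$, we have $\mathfrak n\mathfrak c=(\pi)$. By Dirichlet's unit theorem we may choose $\pi$ with all conjugates $O(N^{1/d})$. Fix a $\Z$-basis $1,\omega_2,\dots,\omega_d$ of $\cO$, and write
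\[
\pi=a-\gamma,\qquad\gamma=a_2\omega_2+\dots+a_d\omega_d .
\]
The integers $a,a_2,\dots,a_d$ lie in $[-A,A]$ if $C_0$ is large enough. We group the roots according to $\mathfrak c$, $\gamma$ and the sign of $N_{K/\Q}(\pi)$. There are $O(A^{d-1})$ groups. Within a group, $a$ determines $\mathfrak n$, and hence the root.

The field $K$ has finitely many proper subfields. Each contains $1$, so it meets the $\Q$-span of $\omega_2,\dots,\omega_d$ in a subspace of dimension at most $d-2$. Thus $\Q(\gamma)\neq K$ for only $O(A^{d-2})$ groups. We remove these groups, which contain $O(A^{d-1})=O(N^{1-1/d})$ roots.

Let $\cL$ be one of the remaining groups, and put $F(X)=N_{K/\Q}(X-\gamma)$. Then $F(a)=mn$, where $m$ is the norm of $\mathfrak c$ multiplied by the sign belonging to $\cL$.

The elements $1,\gamma,\dots,\gamma^{d-1}$ and $c^{d-1}g(\alpha)$ lie in $\cO$, and their coordinates in our basis are $O(N)$. The first $d$ of them are linearly independent. Let $D_0\neq0$ be their determinant, and put $D=c^{d-1}D_0$. Cramer's rule gives
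\[
D\,g(\alpha)=G(\gamma),
\]
where $G\in\Z[X]$ has degree at most $d-1$, and where $D$ and the coefficients of $G$ are $O(N^d)$. Since $g$ is non-constant and $\deg g<d$, we have $g(\alpha)\notin\Q$. So $G$ is non-constant. Finally $\varphi(\gamma)=a$, because $\pi\in\mathfrak n$. Applying $\varphi$ to the last display gives the congruence in \eqref{eq:line}.
\end{proof}

We shall use Weil's bound in the following form (see \cite{Bo}). If $R\in\F_q(X)$ is non-constant, and its numerator and denominator have degree at most $v<q$, then
\begin{equation}\label{eq:Weil}
\sum_{\substack{a\in\F_q\\ a\text{ not a pole of }R}}e\Big(\frac{R(a)}{q}\Big)\ll_v\sqrt q .
\end{equation}

For a function $\psi$ on $\Z$ and $t\in\Z$, put $\partial_t\psi(a):=\psi(a+t)\overline{\psi(a)}$. Given a prime $q$, we call $\psi$ a \emph{rational phase modulo $q$} if there are $U,F\in\F_q[X]$ with $U\neq0$ and $\deg U<\deg F=d$, such that
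\[
\psi(a)=e\Big(\frac{U(a)F(a)^{-1}}{q}\Big)\quad\text{if }F(a)\neq0\text{ in }\F_q,\qquad\psi(a)=0\quad\text{otherwise}.
\]
The complex conjugate of a rational phase is again a rational phase.

\begin{lemma}\label{lem:complete}
Let $l\geq1$. There is $q_0=q_0(d,l)$ such that for every prime $q\geq q_0$, every rational phase $\psi$ modulo $q$, and all integers $t_1,\dots,t_l$ not divisible by $q$, we have
\[
\Big|\E_{a\bmod q}\partial_{t_1}\cdots\partial_{t_l}\psi(a)\Big|\leq q^{-1/4}.
\]
\end{lemma}

\begin{proof}
Assume that $q>2^ld$. Put $R_0=U/F$ and $R_i(X)=R_{i-1}(X+t_i)-R_{i-1}(X)$. The numerator and denominator of $R_i$ have degree at most $2^id$.

We claim that each $R_i$ has a pole in $\overline{\F}_q$. This holds for $R_0$, which is non-zero and vanishes at infinity. Suppose that it holds for $R_{i-1}$ but not for $R_i$. Then the set of poles of $R_{i-1}$ is invariant under translation by $t_i$. So it has at least $q$ elements, which is impossible.

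Thus $R_l$ is non-constant. We have $\partial_{t_1}\cdots\partial_{t_l}\psi(a)=e(R_l(a)/q)$ for all but at most $2^ld$ classes $a$. By \eqref{eq:Weil}, the average is $O_{d,l}(q^{-1/2})$.
\end{proof}

The next lemma is a form of the $q$-analogue of van der Corput's method; compare \cite{GR} and \cite{HB}. We include the proof, since most of the local factors are allowed to be arbitrary.

\begin{lemma}\label{lem:vdC}
Let $0<\eps\leq1/2$ and $C\geq1$. There are positive numbers $\kappa$, $q_1$ and $L_1$, depending only on $d$, $\eps$ and $C$, with the following property.

Let $I$ be a set of $L\geq L_1$ consecutive integers. Let $M\leq L^C$ be square-free, with all prime factors at most $L^{1-\eps}$. For each prime $q\mid M$, let $\psi_q$ be a function of period $q$ with $|\psi_q|\leq1$. Suppose that $M$ has a divisor $M_*\geq L$ such that, for every prime $q\mid M_*$, we have $q\geq q_1$ and $\psi_q$ is a rational phase modulo $q$. Then
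\[
\Big|\E_{a\in I}\prod_{q\mid M}\psi_q(a)\Big|\leq L^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Put $Y=L^{(1-\eps)/2}\geq L^{1/4}$. Every divisor of $M$ which is at least $Y$ has a divisor in $[Y,Y^2]$. Indeed, either it has a prime factor in this interval, or we can multiply its prime factors together until the product first reaches $Y$. Applying this first to $M_*$, and then repeatedly to what remains of $M$, we obtain
\[
M=M_0M_1\cdots M_l,\qquad M_0\mid M_*,\qquad M_0\geq L^{1/4},\qquad M_i\leq L^{1-\eps}\quad(0\leq i\leq l).
\]
Here $l=\lceil4C\rceil+1$, and some of $M_1,\dots,M_l$ may equal $1$. Set
\[
\tau=\min\Big(\eps,\frac1{8l}\Big),\qquad H=\lfloor L^{\tau}\rfloor,\qquad q_1=q_0(d,l),\qquad\phi_i=\prod_{q\mid M_i}\psi_q .
\]
Note that $HM_i\leq L$.

Suppose that $\Psi$ is supported on $L$ consecutive integers, and that $\phi$ has period $M_i$ and $|\phi|\leq1$. Then
\[
\sum_a\Psi(a)\phi(a)=\sum_a\phi(a)\E_{1\leq v\leq H}\Psi(a+vM_i).
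\]
The average on the right is non-zero for at most $2L$ values of $a$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:step}
\Big|\frac1L\sum_a\Psi(a)\phi(a)\Big|^2\leq2\E_{1\leq v,v'\leq H}\Big|\frac1L\sum_a\partial_{(v-v')M_i}\Psi(a)\Big| .
\end{equation}
The operators $\partial_t$ respect products, periods and the bound $1$, and they do not enlarge supports. We may therefore use \eqref{eq:step} to remove the factors of periods $M_l,\dots,M_1$ in turn, applying the Cauchy--Schwarz inequality to the outer averages at each step. If $S$ denotes the average in the lemma, the result is
\begin{equation}\label{eq:iterated}
|S|^{2^l}\ll_l\E_{\substack{1\leq v_i,v_i'\leq H\\(1\leq i\leq l)}}\Big|\frac1L\sum_a\partial_{t_1}\cdots\partial_{t_l}(\mathbf 1_I\phi_0)(a)\Big|,\qquad t_i=(v_i-v_i')M_i .
\end{equation}

The terms with $v_i=v_i'$ for some $i$ contribute at most $l/H$. In the other terms, $V=\prod_i|v_i-v_i'|$ satisfies $1\leq V\leq L^{1/8}$. The function $\partial_{t_1}\cdots\partial_{t_l}\mathbf 1_I$ is the indicator function of a subinterval of $I$. We split this subinterval into complete periods modulo $M_0$ and fewer than $M_0$ further points. Since $M$ is square-free, a prime $q\mid M_0$ with $q\nmid V$ divides none of the $t_i$. By the Chinese remainder theorem and Lemma \ref{lem:complete}, each of these terms of \eqref{eq:iterated} is at most
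\[
\frac{M_0}{L}+\prod_{q\mid M_0,\ q\nmid V}q^{-1/4}\leq L^{-\eps}+\Big(\frac{V}{M_0}\Big)^{1/4}\leq L^{-\eps}+L^{-1/32}.
\]
As $l\geq5$, we get $|S|^{2^l}\ll_lL^{-\tau}$. The lemma follows with $\kappa=\tau/2^{l+1}$.
\end{proof}

Finally, we record a standard consequence of the Erd\H{o}s--Tur\'an--Koksma inequality (see \cite[Theorem 1.21]{DT}).

\begin{lemma}[Erd\H{o}s, Tur\'an, Koksma]\label{lem:ETK}
For every finite non-empty set $\cS$ of roots and every integer $H\geq2$,
\[
\disc(\cS)\ll_d\frac1H+(\log H)^{d-1}\max_{0<|\bh|\leq H}\Big|\E_{(n,\nu)\in\cS}e\big(\bh\cdot\Theta(n,\nu)\big)\Big| .
\]
\end{lemma}

\section{Proof of Proposition \ref{prop:remove}}

\begin{proof}
We may assume that $\cB$ is not empty. For $a\in\cB$, choose $\xi_a$ of modulus $1$ such that $\xi_a\E_yb(y)u(a,y)e(j_a\lambda_y)$ is real and positive. Put
\[
T(y):=\E_{a\in\cB}\xi_a\,u(a,y)\,e(j_a\lambda_y).
\]
Then $\delta\leq\E_y|T(y)|$. By H\"older's inequality,
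\[
\delta^s\leq\E_y|T(y)|^s=\E_yc(y)\,T(y)^s
\]
for some numbers $c(y)$ of modulus $1$.

For $\ba=(a_1,\dots,a_s)\in\cA^s$, put $u(\ba,y)=\prod_{i\leq s}u(a_i,y)$. For $\ba\in\cB^s$, put $j_{\ba}=j_{a_1}+\dots+j_{a_s}$. We expand $T(y)^s$ and apply H\"older's inequality once more, to get
\[
\delta^{2ks}\leq\E_{\ba\in\cB^s}\Big|\E_yc(y)\,e(j_{\ba}\lambda_y)\,u(\ba,y)\Big|^{2k}.
\]
Now $j_{\ba}$ is an integer with $|j_{\ba}|\leq sJ$. By positivity we may sum over all such integers, and then extend the sum over $\ba$ from $\cB^s$ to $\cA^s$. Hence
\begin{equation}\label{eq:positivity}
\Big(\frac{|\cB|}{|\cA|}\Big)^s\delta^{2ks}\leq\sum_{|j|\leq sJ}\ \E_{\ba\in\cA^s}\Big|\E_yc_j(y)\,u(\ba,y)\Big|^{2k},\qquad c_j(y):=c(y)e(j\lambda_y).
\end{equation}
The coefficients $c_j(y)$ do not depend on $\ba$. Expanding the $2k$-th power, we see that the $j$-th term on the right of \eqref{eq:positivity} equals
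\[
\E_{y_1,\dots,y_{2k}}\Big(\prod_{i=1}^kc_j(y_i)\overline{c_j(y_{k+i})}\Big)\Big(\E_{a\in\cA}\prod_{i=1}^ku(a,y_i)\overline{u(a,y_{k+i})}\Big)^s .
\]
Since $|c_j(y)|=1$, the triangle inequality gives \eqref{eq:remove}.
\end{proof}

\section{Proof of Proposition \ref{prop:weyl}}

We may assume that $\eps\leq1/2$, since otherwise the range \eqref{eq:range} is empty. By \eqref{eq:range}, $Q$ is large when $N$ is large, and
\begin{equation}\label{eq:logN}
\log N\leq Q^{1-\eps/2}.
\end{equation}

\subsection{Splitting the phase}

Apply Lemma \ref{lem:lines} to $g(X)=h_1X+\dots+h_{d-1}X^{d-1}$. Fix one of the sets $\cL$, with its data $m,D,F,G$. Let $\cQ'$ be the set of $(q,\rho)\in\cQ$ such that $q$ divides neither $mD$ nor the leading coefficient of $G$. Only $O(\log N)$ members of $\cQ$ are omitted. So \eqref{eq:PIT} and \eqref{eq:logN} give $|\cQ'|\sim Q/\log Q$, uniformly in $\cL$ and $\bh$.

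For $\bq=(q,\rho)\in\cQ'$, let $D_q$ be an integer with $DD_q\equiv1\pmod q$, and define
\[
\lambda_{\bq}:=\frac{D_q}{q},\qquad U_{\bq}(X):=m\big(g(\rho)-D_qG(X)\big)\in\F_q[X].
\]
By the definition of $\cQ'$, we have $1\leq\deg U_{\bq}\leq d-1$. Let $a\mapsto u(a,\bq)$ be the rational phase modulo $q$ given by $U_{\bq}$ and the reduction of $F$.

Now let $\br=(n,r)\in\cL$ correspond to the integer $a$. Let $t$ be the residue of $g(r)$ modulo $n$, with $0\leq t<n$. By \eqref{eq:line},
\[
j_a:=\frac{G(a)-Dt}{n}
\]
is an integer. It is $O(N^dA^{d-1})$, so for large $N$ we have
\[
|j_a|\leq J:=N^{d+1}.
\]

Let $\bq\in\cQ'$. Since $F(a)=mn$ and $q\nmid m$, we have $u(a,\bq)=0$ exactly when $q\mid n$. Suppose that $q\nmid n$, and let $\br*\bq=(nq,\nu)$. Then $g(\nu)=t+nz$ for an integer $z$, and
\[
Dnz\equiv Dg(\rho)-Dt=Dg(\rho)-G(a)+nj_a\pmod q .
\]
The inverse of $n$ modulo $q$ is $mF(a)^{-1}$. Therefore
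\[
z\equiv U_{\bq}(a)F(a)^{-1}+D_qj_a\pmod q .
\]
As $0\leq t/(nq)<1/Q$, it follows that
\[
e\big(\bh\cdot\Theta(\br*\bq)\big)=e\Big(\frac{z}{q}+\frac{t}{nq}\Big)=u(a,\bq)\,e(j_a\lambda_{\bq})+O\Big(\frac1Q\Big).
\]
Summing over $\bq$, we obtain
\begin{equation}\label{eq:split}
W(\br)=\sum_{\bq\in\cQ'}b(\bq)\,u(a,\bq)\,e(j_a\lambda_{\bq})+O(\log N).
\end{equation}

\subsection{Estimating the correlations}

Let $\cA=\Z\cap[-A,A]$ and $L=|\cA|$, so that $N^{1/d}\leq L\leq N$. Put
\[
B:=\frac{5(d+2)}{\eps},\qquad k:=\Big\lceil\frac{B\log N}{\log Q}\Big\rceil .
\]
Then
\begin{equation}\label{eq:Qk}
N^B\leq Q^k\leq N^{B+1}.
\end{equation}
Call a tuple $(\bq_1,\dots,\bq_{2k})\in(\cQ')^{2k}$ \emph{good} if at least $k$ primes occur exactly once among its moduli $q_1,\dots,q_{2k}$. Call it \emph{bad} otherwise.

We first count the bad tuples. Say that a position $i$ is a repeat if $q_i=q_{i'}$ for some $i'<i$. In a bad tuple, more than $k$ positions carry a prime which occurs at least twice, and at least half of these positions are repeats. Choose the entries one after another, uniformly from $\cQ'$. Whatever the earlier entries are, a position is a repeat with probability at most $2kd/|\cQ'|$. By \eqref{eq:logN} and \eqref{eq:Qk},
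\[
\frac{2kd}{|\cQ'|}\ll\frac{\log N}{Q}\leq Q^{-\eps/2}.
\]
There are $4^k$ sets of positions. So for large $N$, the proportion of bad tuples is at most
\begin{equation}\label{eq:bad}
4^k\Big(\frac{2kd}{|\cQ'|}\Big)^{k/2}\leq Q^{-\eps k/5}\leq N^{-d-2}.
\end{equation}

Next consider a good tuple. Let $M$ be the product of the distinct primes among $q_1,\dots,q_{2k}$, and let $M_*$ be the product of those which occur exactly once. Collecting the factors which belong to the same prime, we can write
\[
\prod_{i=1}^ku(a,\bq_i)\overline{u(a,\bq_{k+i})}=\prod_{q\mid M}\psi_q(a),
\]
where $\psi_q$ has period $q$ and $|\psi_q|\leq1$. If $q\mid M_*$, then $\psi_q$ is a rational phase modulo $q$. For large $N$, \eqref{eq:range} and \eqref{eq:Qk} give
\[
M\leq(2Q)^{2k}\leq Q^{4k}\leq L^{4d(B+1)},\qquad M_*\geq Q^k\geq L,\qquad2Q\leq L^{1-\eps}.
\]
So Lemma \ref{lem:vdC} applies with $C=4d(B+1)$. It yields $\kappa=\kappa(d,\eps)>0$ such that
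\begin{equation}\label{eq:good}
\Big|\E_{a\in\cA}\prod_{i=1}^ku(a,\bq_i)\overline{u(a,\bq_{k+i})}\Big|\leq N^{-\kappa/d}
\end{equation}
for every good tuple.

\subsection{The proof}

\begin{proof}
With $B$ and $\kappa$ now fixed, set
\[
s:=\Big\lceil\frac{d(d+2)}{\kappa}\Big\rceil,\qquad\eta:=\min\Big(\frac{\eps}{4},\ \frac1{2d},\ \frac{1}{(2B+4)s}\Big).
\]
These numbers depend only on $d$ and $\eps$.

We apply Proposition \ref{prop:remove} with $\cY=\cQ'$ and $\delta=Q^{-\eta}$. Suppose that $\br\in\cL$ and $|W(\br)|>Q^{1-\eta}$. By \eqref{eq:logN}, the sum on the right of \eqref{eq:split} has modulus at least $Q^{1-\eta}/2$. Since $|\cQ'|\leq Q/2$, the integer $a$ corresponding to $\br$ lies in the set $\cB$ of Proposition \ref{prop:remove}.

By \eqref{eq:remove}, \eqref{eq:bad} and \eqref{eq:good},
\[
\Big(\frac{|\cB|}{L}\,\delta^{2k}\Big)^s\leq(2sN^{d+1}+1)\big(N^{-d-2}+N^{-\kappa s/d}\big)\leq\frac{6s}{N}.
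\]
Also $\delta^{-2k}\leq N^{2(B+1)\eta}$, by \eqref{eq:Qk}. Hence
\[
|\cB|\ll L\,N^{-1/s+2(B+1)\eta}\ll A\,N^{-2\eta}.
\]

We sum this over the $O(A^{d-1})$ sets $\cL$, and add the roots removed in Lemma \ref{lem:lines}. The number of $\br\in\cR(N)$ with $|W(\br)|>Q^{1-\eta}$ is then
\[
\ll A^dN^{-2\eta}+N^{1-1/d}\ll N^{1-2\eta}.
\]
This is at most $N^{1-\eta}$ when $N$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:semiprime}}

\begin{proof}
Let $\cP$ be as in Remark \ref{rem:subset}, and allow implied constants to depend on $\cP$. Let $\cS$ be the set of roots $\br*\bq$ with $\br=(p,r)\in\cP$, $\bq=(q,\rho)\in\cP$, $q<p$ and $pq\leq x$. By \eqref{eq:PIT}, we may take for $\cP$ the set of all roots to prime moduli, and then $\cS=\cS(x)$.

Let $Q$ run over the powers of $2$ with
\begin{equation}\label{eq:dyadic}
(\log x)^2\leq Q\leq x^{1/(2d+1)}.
\end{equation}
Let $\cS'$ be the part of $\cS$ in which $q$ lies in one of the intervals $(Q,2Q]$. These intervals cover the range $2(\log x)^2<q\leq x^{1/(2d+1)}$. For each $\bq\in\cP$ in this range there are $\gg x/(q\log x)$ choices of $\br$. So partial summation gives
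\begin{equation}\label{eq:size}
|\cS'|\gg\frac{x\log_2x}{\log x}.
\end{equation}
On the other hand, by \eqref{eq:PIT} and Mertens' theorem,
\begin{equation}\label{eq:rest}
|\cS\setminus\cS'|\ll\frac{x}{\log x}\Big(\sum_{q\leq2(\log x)^2}\frac1q+\sum_{x^{1/(2d+1)}<q\leq\sqrt x}\frac1q\Big)\ll\frac{x\log_3x}{\log x}.
\end{equation}

We now estimate the Weyl sums over $\cS'$. Let $0<|\bh|\leq\log x$, let $Q$ satisfy \eqref{eq:dyadic}, and put $N=x/Q$. Then $N\geq\sqrt x$, and \eqref{eq:range} holds with $\eps=1/(2d)$. Let $\eta$ be the corresponding constant of Proposition \ref{prop:weyl}. The roots with $Q<q\leq2Q$ contribute
\begin{equation}\label{eq:block}
\sum_{\substack{\br=(p,r)\in\cP\\ 2Q<p\leq N}}\ \sum_{\substack{\bq\in\cP\cap\cQ\\ q\leq x/p}}e\big(\bh\cdot\Theta(\br*\bq)\big)+O(Q^2),
\end{equation}
where the error term accounts for $p\leq2Q$. All the roots $\br$ in \eqref{eq:block} lie in $\cR(N)$ when $x$ is large.

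To deal with the condition $q\leq x/p$, put $T=\lfloor(\log x)^2\rfloor$ and $Q_i=Q(1+i/T)$ for $1\leq i\leq T$. For each $i$, apply Proposition \ref{prop:weyl} with $b$ the indicator function of $\{\bq\in\cP\cap\cQ:\ q\leq Q_i\}$. The $T$ exceptional sets together contain at most $TN^{1-\eta}$ roots $\br$, and for these we bound the inner sum in \eqref{eq:block} by $O(Q)$. For any other $\br$, choose $Q_i$ within $Q/T$ of $\min(x/p,2Q)$. Since $Q\geq T$, the inner sum is then $O(Q^{1-\eta}+Q/T)$. Hence \eqref{eq:block} is
\[
\ll\frac{x}{\log x}\Big(Q^{-\eta}+\frac1T\Big)+Tx^{1-\eta/2}+Q^2 .
\]
Summing over the powers of $2$ in \eqref{eq:dyadic}, we get
\[
\sum_{(n,\nu)\in\cS'}e\big(\bh\cdot\Theta(n,\nu)\big)\ll\frac{x}{(\log x)^{1+2\eta}}\qquad(0<|\bh|\leq\log x).
\]

By \eqref{eq:size} and Lemma \ref{lem:ETK} with $H=\lfloor\log x\rfloor$, this gives
\begin{equation}\label{eq:mainpart}
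\disc(\cS')\ll(\log x)^{-\eta}.
\end{equation}
Finally, \eqref{eq:size}, \eqref{eq:rest} and \eqref{eq:mainpart} show that
\[
\disc(\cS)\leq\disc(\cS')+\frac{|\cS\setminus\cS'|}{|\cS|}\ll\frac{\log_3x}{\log_2x}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:bilinear}}

\begin{proof}
Let $\eta$ be as in Proposition \ref{prop:weyl}, and put $\eta_0=\eta/(3d)$.

For (A), let $H=\lfloor Q^{\eta/(2d)}\rfloor$. Apply Proposition \ref{prop:weyl} with $b=1$ to each $\bh$ with $0<|\bh|\leq H$. The union of the exceptional sets has size $O(H^{d-1}N^{1-\eta})=O(N^{1-\eta/2})$. Let $\br=(n,r)$ lie outside this union. Since $n$ has $O(\log N)$ prime factors, \eqref{eq:PIT} and \eqref{eq:logN} show that there are $\gg Q/\log Q$ roots $\bq\in\cQ$ with $q\nmid n$. By Lemma \ref{lem:ETK}, the discrepancy in (A) is
\[
\ll Q^{-\eta/(2d)}+Q^{-\eta}(\log Q)^d .
\]
This proves (A) for large $N$.

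The sum in (B) is $\sum_{\br}w(\br)W(\br)$. The roots which are exceptional in Proposition \ref{prop:weyl} contribute $O(QN^{1-\eta})$. The other roots contribute at most $Q^{1-\eta}\sum_{\br}|w(\br)|$.
\end{proof}

\section{Discussion and Open Problems}

Our results do not prove the conjecture for prime moduli. Proposition \ref{prop:remove} needs the average over the second prime $q$, and without that average we obtain no cancellation. The bound in Theorem \ref{thm:semiprime} reflects the same limitation. On the main part of the moduli we save a power of $\log x$, by \eqref{eq:mainpart}. The weaker final rate comes from the moduli in \eqref{eq:rest}, which we estimate trivially.

\begin{problem}
Prove equidistribution, in every degree, for the moduli $pq$ with $p\leq N$ and $q\leq Q(N)$, where $Q(N)$ tends to infinity arbitrarily slowly.
\end{problem}

\begin{remark}
In \eqref{eq:bad} the proportion of bad tuples has to be smaller than $1/J$. This is why our argument needs more than $\log N$ primes $q$.
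\end{remark}

At the other end of the range, the families of Lemma \ref{lem:lines} have length about $N^{1/d}$, and the proof of Lemma \ref{lem:vdC} shifts the variable $a$ by multiples of the primes $q$. This accounts for the upper limit in \eqref{eq:range}.

\begin{problem}
Prove equidistribution, in every degree, for the moduli $pq$ with $p$ and $q$ of the same size.
\end{problem}

The exponent $\eta_0$ given by the proof is of the shape $\exp(-O(d^2/\eps))$. The exponential loss comes from the repeated differencing in \eqref{eq:iterated}.

\begin{problem}
Does Theorem \ref{thm:bilinear} hold with $1/\eta_0$ bounded by a polynomial in $d$ and $1/\eps$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Bo} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. \textbf{88} (1966), 71--105.

\bibitem{Da} C. Dartyge, \emph{Le probl\`eme de Tch\'ebychev pour le douzi\`eme polyn\^ome cyclotomique}, Proc. London Math. Soc. (3) \textbf{111} (2015), 1--62.

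\bibitem{DM} C. Dartyge and J. Maynard, \emph{On the largest prime factor of quartic polynomial values: the cyclic and dihedral cases}, arXiv:2212.03381.

\bibitem{DT} M. Drmota and R. F. Tichy, \emph{Sequences, Discrepancies and Applications}, Lecture Notes in Math. 1651, Springer, Berlin, 1997.

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic nonresidues}, in: Analytic Number Theory (Allerton Park, IL, 1989), Progr. Math. 85, Birkh\"auser, Boston, 1990, 269--309.

\bibitem{HB} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. (3) \textbf{82} (2001), 554--596.

\bibitem{H64} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika \textbf{11} (1964), 39--49.

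\bibitem{H78} C. Hooley, \emph{On the greatest prime factor of a cubic polynomial}, J. Reine Angew. Math. \textbf{303/304} (1978), 21--50.

\bibitem{Hr} E. Hrushovski, \emph{Ax's theorem with an additive character}, EMS Surv. Math. Sci. \textbf{8} (2021), 179--216.

\bibitem{Ka} A. A. Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Math. \textbf{59} (1995), 721--740.

\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Equidistribution from the Chinese Remainder Theorem}, Adv. Math. \textbf{385} (2021), 107776; arXiv:2003.12965.

\bibitem{To} \'A. T\'oth, \emph{Roots of quadratic congruences}, Internat. Math. Res. Notices (2000), no. 14, 719--739.

\bibitem{We} M. Welsh, \emph{Parameterizing roots of polynomial congruences}, Algebra Number Theory \textbf{16} (2022), 881--918; arXiv:2008.00538.

\end{thebibliography}

\end{document}
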